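\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ev}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tv}[1]{\lVert #1\rVert_{TV}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\begin{document}

\title[Cutoff for rank-based models]{Cutoff and the exact mixing time of rank-based models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the total variation mixing time of large systems of rank-based diffusions, including its leading constant. The drifts and the volatilities follow general profiles, so the system need not be reversible and its invariant distribution need not be explicit. We prove that a system of $n$ particles, observed together with the names of the particles, has a cutoff at time $(\log n)/(2\lambda)$. Here $\lambda$ is the best constant in an explicit one-dimensional Hardy inequality. For the Atlas model with unit volatilities and drift $\delta$ on the lowest particle, the cutoff is at time $\delta^{-2}n^2\log n$. The proof combines a contraction estimate at the exact rate with a new bound on the distance to uniformity of a monotone random permutation. In Stochastic Portfolio Theory the result gives the time at which a rank-based market forgets its past.
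\end{abstract}

\maketitle

\section{Introduction}

In a rank-based model, $n$ particles move on the real line, and the drift and the volatility of each particle are dictated by its current rank. Given real constants $\delta_1,\dots,\delta_n$ and positive constants $\sigma_1,\dots,\sigma_n$, the positions solve
\begin{equation}\label{sde}
dX_i(t)=\delta_{r_i(t)}\,dt+\sigma_{r_i(t)}\,dW_i(t),\qquad i=1,\dots,n.
\end{equation}
Here $r_i(t)$ is the rank of $X_i(t)$ from the bottom, and the $W_i$ are independent standard Brownian motions. We call $i$ the \emph{name} of the particle and use names to break ties. The equation has a weak solution, which is unique in law and strong Markov \cite{BP}.

Let $\tilde X$ be obtained from $X$ by subtracting the average of the coordinates, and let $\overline\delta$ be the average drift. If the sums $\sum_{i\le k}(\delta_i-\overline\delta)$, $1\le k<n$, are positive, then the spacings between consecutive particles have a unique invariant distribution $\nu$ \cite{PP,IPBKF}. Assigning the names uniformly at random gives the invariant distribution $\tilde\nu$ of $\tilde X$. When $\sigma_k^2$ is an affine function of $k$, the measure $\nu$ is a product of exponential laws. In general no formula for it is known.

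How long does it take to reach this equilibrium? Geometric ergodicity, without explicit constants, was proved by Budhiraja and Lee \cite{BL} and by Ichiba, Pal and Shkolnikov \cite{IPS}. For equal volatilities, \cite{IPS} gives explicit deviation bounds for time averages, and Jourdain and Malrieu \cite{JM} prove a Poincar\'e inequality uniform in $n$ for uniformly decreasing drifts. For general coefficients, Banerjee and Budhiraja \cite{BB}, building on Blanchet and Chen \cite{BC}, bound the Wasserstein distance of the spacings from $\nu$. For the Atlas model, in which $\sigma_k\equiv1$, $\delta_1=\delta>0$ and the other drifts vanish, their bound on the relaxation time is of order $n^6(\log n)^2$. Banerjee and Brown \cite{BBr} treat perturbations of the equilibrium of that model. The long-time behavior of the limiting equation as $n\to\infty$ is studied by Jourdain and Reygner \cite{JR1}.

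The results on the particle system are upper bounds. In this paper we find the mixing time itself. We show that the total variation distance falls from one to zero at an explicit time, a behavior known as \emph{cutoff}. This is proved for the whole process $\tilde X$, and not only for the spacings.

\subsection{The question in stochastic portfolio theory}

In the market models of \cite{F,BFK,FK}, $X_i$ is the logarithm of the capitalization of company $i$. Observing $\tilde X$ amounts to observing the market weights $\mu_i=e^{X_i}/\sum_je^{X_j}$. Observing the spacings amounts to observing the ranked weights, that is, the capital distribution curve.

Two issues are central in \cite{IPS}. One is the speed at which this curve returns to equilibrium. The other is the speed at which individual companies spread over the ranks. Observed volatilities depend strongly on the rank \cite{FK}, so both should be understood without reversibility. Our theorem shows that the two are governed by the same constant.

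\subsection{Main results}

We let the coefficients follow fixed profiles.

\begin{asmp}\label{asmp}
There are a continuous function $\sigma:[0,1]\to(0,\infty)$ and a function $a\in C^1[0,1]$ such that
\[
\sigma_k=\sigma(k/n)\quad(1\le k\le n),\qquad \sum_{i=1}^k(\delta_i-\overline\delta)=n\,a(k/n)\quad(1\le k<n).
\]
The function $a$ is positive on $(0,1)$, and $a$ and $a'$ do not vanish together at $0$ or at $1$.
\end{asmp}

We call an endpoint \emph{free} if $a$ vanishes there, and \emph{pushed} otherwise. At a pushed end the extreme particle receives a drift of order $n$. Two free ends give mean-field models as in \cite{JM,JR1,JR2}. The choice $a(u)=g(1-u)$ gives the Atlas model with $\delta_1=ng$, as normalized in \cite{F,BFK}, with an arbitrary volatility profile. Define
\begin{equation}\label{lambda}
w=\frac{\sigma^2}{2a^2},\qquad
\lambda=\inf_{0\ne\varphi\in C_c^\infty(0,1)}\frac{\int_0^1\varphi'(u)^2\,du}{\int_0^1w(u)\varphi(u)^2\,du},\qquad
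t_n=\frac{\log n}{2\lambda}.
\end{equation}
Hardy's inequality, and the sharpness of its constant near an endpoint, show that
\begin{equation}\label{edge}
\lambda>0,\qquad\text{and}\qquad \lambda\le\frac{a'(u)^2}{2\sigma(u)^2}\quad\text{at each free end }u.
\end{equation}

For $u\in\{0,1\}$ put $\theta_u=2|a'(u)|/\sigma(u)^2$ if $u$ is free, and $\theta_u=0$ otherwise. Let $V_s(x)=x^2+e^{-s\theta_0x}+e^{s\theta_1x}$. A sequence of centered configurations $x^n\in\rr^n$ is \emph{regular} if
\[
\sup_n\frac1n\sum_{i=1}^nV_s(x_i^n)<\infty\qquad\text{for every }s\in(0,1).
\]
Uniformly bounded configurations are regular. At a free end the condition allows tails as heavy as those of the equilibrium. Some condition is needed, because a remote particle delays mixing for an arbitrarily long time. Write $P_t$ for the transition kernel of $\tilde X$, and set
\[
d_n(x,t)=\tv{P_t(x,\cdot)-\tilde\nu}\in[0,1].
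\]

\begin{thm}\label{main}
Let Assumption \ref{asmp} hold and let $0<\varepsilon<1$. The following limits hold as $n\to\infty$.
\begin{enumerate}
\item[(i)] For every regular sequence, $d_n(x^n,(1+\varepsilon)t_n)\to0$.
\item[(ii)] If all particles start at the same point, then $d_n(0,(1-\varepsilon)t_n)\to1$. The same limit holds for the distance between the law of the spacings and $\nu$.
\item[(iii)] The cutoff also takes place from a typical equilibrium configuration:
\[
\int d_n(x,(1-\varepsilon)t_n)\,\tilde\nu(dx)\to1,\qquad \int d_n(x,(1+\varepsilon)t_n)\,\tilde\nu(dx)\to0 .
\]
\end{enumerate}
\end{thm}

In particular, for each $K$ the worst-case mixing time over $\max_i|x_i|\le K$ is $(1+o(1))t_n$, both for $\tilde X$ and for the spacings. For $a(u)=1-u$ and $\sigma\equiv1$ we have $\lambda=1/2$, and Brownian scaling gives the following.

\begin{cor}
The Atlas model with $\sigma_k\equiv1$ and $\delta_1=\delta$, started from a single point or from a typical equilibrium configuration, has a cutoff at time $\delta^{-2}n^2\log n$.
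\end{cor}

The names are handled by an inequality which involves no dynamics. We view a permutation $\pi$ of $\{1,\dots,n\}$ as placing the name $\pi(k)$ at rank $k$. A law $p$ on permutations is \emph{monotone} if
\[
p((i\;j)\circ\pi)\ge p(\pi)\qquad\text{whenever } i<j \text{ and } \pi^{-1}(i)>\pi^{-1}(j).
\]
Let $p^{(i)}$ be the image of $p$ under the exchange of the names $i$ and $i+1$. Put $\xi_k=(n+1-k)^{-1/2}-k^{-1/2}$ and
\[
R(p)=\ev_p\sum_{k=1}^n\xi_k\,\xi_{\pi(k)},\qquad D(p)=\sum_{i=1}^{n-1}\tv{p-p^{(i)}}.
\]

\begin{thm}\label{perm}
Let $U$ be the uniform law. There is an absolute constant $C$ such that every monotone law $p$ satisfies
\[
\tv{p-U}\le C(\log n)^2\big(\sqrt n\,R(p)+D(p)\big)+C/n .
\]
\end{thm}

\begin{rmk}
The use of a monotone, approximate eigenfunction together with a monotone coupling comes from Wilson \cite{Wi}. For the adjacent transposition shuffle that method misses the constant in the upper bound. Lacoin \cite{La} found the constant by exploiting the monotonicity of the density, together with censoring inequalities; see Defant \cite{De} for the cycle. Theorem \ref{perm} is inspired by \cite{La}, but it needs no censoring. This matters here, since the names are shuffled at the collision times of a process whose law we do not know.

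Among diffusions, cutoff is known for the Dyson--Ornstein--Uhlenbeck process \cite{BCL}. Salez \cite{Sa} gives a general criterion for reversible diffusions of nonnegative curvature, which does not locate the cutoff. We do not determine the width of the window.
\end{rmk}

\begin{rmk}
For $\sigma_k\equiv1$, the last theorem of the 2011 preprint of \cite{IPS} states a Poincar\'e constant $1/\sum_k(\delta_k-\overline\delta)^2$ for $\tilde X$. Under Assumption \ref{asmp} this is $O(1/n)$. It cannot be correct for large $n$, because one coordinate has variance of order one under $\tilde\nu$ by Lemma \ref{lln}. We make no use of that statement.
\end{rmk}

\subsection{Outline}
Section \ref{ranked} collects facts about the ranked system and proves a law of large numbers. Section \ref{contraction} proves contraction at every rate below $\lambda$. Theorem \ref{perm} is proved in Section \ref{permsec} and Theorem \ref{main} in Section \ref{proofsec}. Section \ref{appl} contains explicit examples and a consequence for portfolios.

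\section{The ranked system}\label{ranked}

From now on we take $\overline\delta=0$, which does not affect $\tilde X$. The positive constants $c,C$ may depend on $a$, $\sigma$ and on parameters fixed earlier, but never on $n$. ``With high probability'' means with probability tending to one as $n\to\infty$. We write $|\cdot|_p$ for the $\ell^p$ norm, and $f(z)$ for the vector $(f(z_k))_k$. Assumption \ref{asmp} gives, uniformly in $k$,
\begin{equation}\label{drifts}
\delta_k=a'(k/n)+o(1)+na(0)1_{\{k=1\}}-na(1)1_{\{k=n\}}.
\end{equation}

Let $\cC=\{v\in\rr^n:v_1\le\dots\le v_n,\ \sum_kv_k=0\}$. Every element of this cone is a nonnegative combination of the vectors $e^1,\dots,e^{n-1}$ given by
\begin{equation}\label{rays}
e^k_i=1_{\{i>k\}}-\frac{n-k}n,\qquad\text{so that}\qquad \ip{e^k,y}=\frac1n\sum_{i\le k<j}(y_j-y_i).
\end{equation}
Thus $\ip{v,y}\ge0$ if $v\in\cC$ and $y$ is nondecreasing. Since $a(u)\ge c\min(u,1-u)$, every nondecreasing $y$ also satisfies
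\begin{equation}\label{confine}
\ip{\delta,y}=-\sum_{k<n}na(k/n)(y_{k+1}-y_k)\le-c\sum_k|y_k-y_{\lceil n/2\rceil}|.
\end{equation}

\subsection{Synchronous coupling}

Let $Z(t)\in\cC$ be the increasing rearrangement of $\tilde X(t)$. It is in linear bijection with the spacings, and we write $\nu$ also for its invariant law. By \cite[Section 4]{IPBKF}, whether or not triple collisions occur,
\begin{equation}\label{Z}
dZ_k=\delta_k\,dt+dM_k+\tfrac12(dL_{k-1}-dL_k),\qquad M_k=\sigma_kB_k-\frac1n\sum_j\sigma_jB_j .
\end{equation}
Here $B_k=\sum_i\int1_{\{r_i=k\}}dW_i$ are independent Brownian motions, $L_0=L_n=0$, and $L_k$ is a continuous nondecreasing process which grows only when $Z_k=Z_{k+1}$.

Equation \eqref{Z} describes normal reflection in a convex cone and has a unique strong solution. Ties at a fixed positive time have probability zero \cite{HW}, and $\nu$ has moments of all orders \cite{BL}. Different solutions of \eqref{Z} will always be driven by the same $B$. We write $Z^0$ for the solution started at $0$ and $Z^*$ for the stationary solution.

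Let $s_k^2=\sigma_k^2+O(1/n)$ be the variance rate of $M_k$. For $f\in C^2(\rr)$ and a vector process $v$, put
\[
(\cG f)_k(z)=\delta_kf'(z_k)+\tfrac12s_k^2f''(z_k),\qquad
d\cI(v,f,Z)=\ip{v,\cG f(Z)}\,dt+\sum_kv_kf'(Z_k)\,dM_k .
\]
The local times cancel in It\^o's formula for $\sum_kf(Z_k)$, so its differential is $d\cI(\mathbf 1,f,Z)$.

\begin{lemma}\label{coupling}
Let $Z,Z'$ solve \eqref{Z} and let $\Delta=Z-Z'$.
\begin{enumerate}
\item[(i)] The norms $|\Delta|_1$ and $|\Delta|_2$ are nonincreasing in time.
\item[(ii)] If $\Delta(0)\in\cC$, then $\Delta$ stays in $\cC$, and for nondecreasing $f\in C^2(\rr)$,
\[
d\ip{\Delta,f(Z)}\le d\cI(\Delta,f,Z),\qquad d\ip{\Delta,f(Z')}\ge d\cI(\Delta,f,Z').
\]
\item[(iii)] For deterministic initial states, the laws of $Z(1)$ and $Z'(1)$ are within $C|\Delta(0)|_2$ in total variation.
\item[(iv)] For a deterministic initial state, a function of $Z(t)$ which is $1$-Lipschitz for $|\cdot|_2$ has variance at most $Ct$.
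\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta_{k+1}\le\Delta_k$ when $L_k$ grows, and $\Delta_{k+1}\ge\Delta_k$ when $L'_k$ grows. Hence for convex $f\in C^1$,
\[
d\sum_kf(\Delta_k)=\frac12\sum_k\big(f'(\Delta_{k+1})-f'(\Delta_k)\big)(dL_k-dL_k')\le0,
\]
which gives (i).

The first claim of (ii) is the known fact that the synchronous coupling preserves the coordinatewise order of the spacings \cite{KW}. By the product rule, $d\ip{\Delta,f(Z)}-d\cI(\Delta,f,Z)$ equals
\[
-\frac12\sum_k\big(f(Z_{k+1})-f(Z_k)\big)dL_k'+\frac12\sum_k(\Delta_{k+1}-\Delta_k)f'(Z_k)\,dL_k .
\]
The first term is nonpositive. The second vanishes, since $0\le\Delta_{k+1}-\Delta_k\le Z_{k+1}-Z_k$. For $Z'$ the corresponding expression is
\[
\frac12\sum_k\big(f(Z'_{k+1})-f(Z'_k)\big)dL_k+\frac12\sum_k(\Delta_{k+1}-\Delta_k)f'(Z'_k)\,dL'_k\ge0 .
\]

For (iii) we use a coupling by change of measure, as in \cite{ATW}. Add the drift $\Delta(t)/(1-t)$ to the equation for $Z'$ on $[0,1)$. The computation for (i) now gives $|\Delta(t)|_2\le(1-t)|\Delta(0)|_2$. So the two processes meet at time one, and the added drift has norm at most $|\Delta(0)|_2$. Girsanov's theorem and Pinsker's inequality give the claim.

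The same computation shows that adding $\int h\,ds$ to $B$ moves $Z(t)$ by at most $C\int_0^t|h|_2\,ds$. Now (iv) follows from the Gaussian Poincar\'e inequality.
\end{proof}

\subsection{The equilibrium profile}

Define $q$ on $(0,1)$ by $q'=\sigma^2/(2a)$ and $\int_0^1q=0$. Let $F$ be the continuous distribution function with quantile function $q$, and let $J$ be its support. The interval $J$ is bounded at a pushed end. If the end $1$ is free, then $q(1-u)\sim\theta_1^{-1}\log(1/u)$ as $u\downarrow0$, and similarly at $0$.

For $z\in\cC$ let $F_z$ be its empirical distribution function, and let
\[
\rho(z)=\int_\rr|F_z(x)-F(x)|\,dx
\]
be the Wasserstein distance to the profile. Note that $|\rho(z)-\rho(z')|\le|z-z'|_1/n$. For equal volatilities and two free ends, convergence to the profile under $\nu$ was proved by Reygner \cite{Re}.

\begin{lemma}\label{lln}
\begin{enumerate}
\item[(i)] We have $\sup_{t\le n^{1/4}}\rho(Z^*(t))\to0$ in probability. The same holds for every solution with $\rho(Z(0))\to0$.
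\item[(ii)] Let $Z$ be stationary or start from a regular sequence, and let $t=\sqrt{\log n}$. Then $\rho(Z(t))\to0$ in probability, and $n^{-1}\sum_kV_s(Z_k(t))$ is tight for each $s\in(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Two crude bounds.} Let $f(x)=|x|^{p+1}$ with $p\ge1$. By \eqref{confine} and $\sum_k z_k=0$,
\[
\ip{\delta,f'(z)}\le-c\sum_k|z_k-z_{\lceil n/2\rceil}|^p\le-c|z|_p^p .
\]
Stationarity gives $\ev|Z^*|_p^p\le C\,\ev\sum_k|Z_k^*|^{p-1}$, and therefore
\begin{equation}\label{moments}
\ev|Z^*|_p^p\le C_p\,n .
\end{equation}
Next apply Lemma \ref{coupling}(ii) to $\Delta=Z-Z^0$ and $f(x)=x$. We have $\ip{\Delta,Z}\ge0$ and $\ip{\Delta,\delta}\le-c|\Delta|_1$. Since $|\Delta|_1$ is nonincreasing, this yields
\begin{equation}\label{crude}
\ev|Z(t)-Z^0(t)|_1\le C\,\ev|Z(0)|_2^2/t .
\end{equation}

\textbf{Step 2: The limit at a fixed time.} Let $f\in C^2$ have bounded first and second derivatives, and put $A_f(z)=n^{-1}\sum_kf(z_k)$. Compare $Z^*(t)$ with $Z^0(t)$ at $t=n^{1/3}$. By \eqref{moments}, \eqref{crude} and Lemma \ref{coupling}(iv),
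\begin{equation}\label{conc}
\ev|A_f(Z^*)-\ev A_f(Z^*)|\le C\big(1/t+\sqrt{t/n}\big)\le Cn^{-1/3}.
\end{equation}
With \eqref{moments}, this shows that along subsequences $F_{Z^*}$ converges in probability, in the Wasserstein distance, to a deterministic distribution function $G$ of mean zero.

Let $S(u)=\frac12\int_0^u\sigma^2$ and take $f''\in C_c^\infty$. Summation by parts turns the identity $\ev\sum_k(\cG f)_k(Z^*)=0$ into
\[
\ev\int a(F_{Z^*})1_{\{0<F_{Z^*}<1\}}f''\,dx+\ev\int S(F_{Z^*})f'''\,dx=o(1).
\]
Hence the distributional derivative of $S(G)$ is a bounded function, equal to $a(G)$ where $0<G<1$. So $G$ is continuous and its quantile function has derivative $\sigma^2/(2a)$. As its mean is zero, $G=F$.

\textbf{Step 3: Uniformity in time.} The process $A_f(Z^*)$ has a bounded drift, because $|\delta|_1\le Cn$, and its variance rate is $O(1/n)$. Apply \eqref{conc} and a union bound on a grid of small fixed mesh in $[0,n^{1/4}]$. It follows that $A_f(Z^*(t))\to\int f\,dF$ in probability, uniformly on this interval. Smooth compactly supported functions, together with $\sqrt{1+x^2}$, determine Wasserstein convergence. This proves the first claim of (i). The second follows from Lemma \ref{coupling}(i).

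\textbf{Step 4: Proof of (ii).} The claim on $\rho$ follows from (i) and from \eqref{crude}, applied to $Z$ and to $Z^*$. The term $x^2$ in $V_s$ is handled by \eqref{moments} and Lemma \ref{coupling}(i).

Suppose that the end $1$ is free and let $f(x)=e^{s\theta_1x}$. As $s<1$, there is a $u<1$ such that $(\cG f)_k(z)\le-cf(z_k)$ for $k>un$ and large $n$. If $\rho(z)\le K$, then $z_k\le C_K$ for $k\le un$. Thus
\[
\sum_k(\cG f)_k(z)\le-c\sum_kf(z_k)+C_Kn\qquad\text{when }\rho(z)\le K .
\]
On the event that $\rho(Z)\le K$ throughout $[0,t']$, the expectation of $\sum_kf(Z_k(t'))$ given $Z(0)$ is therefore at most $e^{-ct'}\sum_kf(Z_k(0))+C_Kn$.

For a regular start this suffices, since $\sup_{t'\le n^{1/4}}\rho(Z(t'))$ is tight by (i) and Lemma \ref{coupling}(i). For the stationary start, \eqref{moments} with $p=6$ gives $Z^*_n(0)\le n^{1/5}$ with high probability, and we take $t'=n^{1/4}$. The end $0$ is symmetric.
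\end{proof}

\section{Contraction at the exact rate}\label{contraction}

\subsection{Two test functions}

\begin{prop}\label{test}
\begin{enumerate}
\item[(i)] Let $0<\kappa<\lambda$. There are $\eta>0$ and $\psi\in C^2(\rr)$ with $\psi'\ge c$ such that, for large $n$ and all $v,z\in\cC$ with $\rho(z)\le\eta$,
\begin{equation}\label{super}
\ip{v,\cG\psi(z)}\le-\kappa\ip{v,\psi(z)}-c\,\Psi(v,z),
\end{equation}
where
\[
\Psi(v,z)=\ip{v,\psi(z)}+na(0)|v_1|+na(1)v_n .
\]
Toward a free end $u$ we have $\log|\psi(x)|\sim\theta_u|x|/2$. Toward a pushed end $\psi$ grows linearly.
\item[(ii)] Let $\kappa>\lambda$. There are $\eta>0$ and a bounded nondecreasing function $\hat\psi\ge0$ in $C^2(\rr)$ such that, for large $n$ and all $v,z\in\cC$ with $\rho(z)\le\eta$, the quantity $Q=\ip{v,\hat\psi(z)}$ satisfies
\begin{equation}\label{sub}
\ip{v,\cG\hat\psi(z)}\ge-\kappa Q,\qquad Q\ge c|v|_1,\qquad \sum_kv_k^2\hat\psi'(z_k)^2\le CQ^2/n .
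\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $o(1)$ refers to the limit $\eta\to0$, $n\to\infty$. Since $F$ and $q$ are continuous, $\max_k|F(z_k)-k/n|=o(1)$, and $z_{\lceil un\rceil}=q(u)+o(1)$ for fixed $u\in(0,1)$.

\textbf{Step 1: An inequality on the cone.} Let $f$ be continuous and nondecreasing, and strictly increasing on $[q(1/5),q(4/5)]$. We claim that for small $\eta$ and large $n$,
\begin{equation}\label{absorb}
\sum_i|v_i|\,(1+|f(z_i)|)\le C\ip{v,f(z)},\qquad v\in\cC .
\end{equation}
It suffices to take $v=e^k$. Let $h=\lceil n/2\rceil$ and suppose $k\ge h$; the other case is symmetric. Put $y_i=f(z_i)-f(z_h)$, $P=\sum_{j>k}y_j$ and $N=\sum_{i\le h}|y_i|$. Then $N\ge cn$, and $f(z_h)$ is bounded. By \eqref{rays}, and because $(n-k)y_k\le P$,
\[
\ip{e^k,f(z)}\ge\frac P2+\frac{n-k}nN,\qquad \sum_i|e^k_i|(1+|y_i|)\le2(n-k)+2P+\frac{n-k}nN .
\]
This proves \eqref{absorb}.

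\textbf{Step 2: A change of variables.} Let $\cA f=a'(F)f'+\frac12\sigma^2(F)f''$. Suppose that $f'=(\varphi/a)\circ F$ on $J$ for a $C^2$ function $\varphi$. From $F'=2a(F)/\sigma^2(F)$ we get $\cA f=\varphi'\circ F$ and $(f\circ q)'=w\varphi$. Hence, for every constant $\kappa'$,
\begin{equation}\label{intertwine}
\big((\cA f+\kappa'f)\circ q\big)'=\varphi''+\kappa'w\varphi .
\end{equation}

\textbf{Step 3: Construction of $\psi$.} Fix $\kappa'\in(\kappa,\lambda)$. Near an endpoint of $[0,1]$, let $d$ denote the distance to it. Choose a smooth positive function $\varphi_0$ on $(0,1)$ which equals $\sqrt d$ near a free end and $1$ near a pushed end. By \eqref{edge}, the function $r=(\varphi_0''+\kappa'w\varphi_0)^+$ vanishes near the free ends. So it is bounded and continuous.

The form $\int(\chi'^2-\kappa'w\chi^2)$ is bounded and coercive on $H^1_0(0,1)$. Therefore $-\chi''-\kappa'w\chi=r$ has a solution $\chi\in H^1_0$, and testing with $\chi^-$ shows that $\chi\ge0$. At a free end $\chi=O(d^{1/2})$, so $\chi''=O(d^{-3/2})$ and $\chi'=O(d^{-1/2})$. At a pushed end $\chi$ is $C^2$ up to the boundary.

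Put $\varphi=\varphi_0+\chi$ and $\psi'=(\varphi/a)\circ F$ on $J$. Then $\varphi''+\kappa'w\varphi\le0$, so $\cA\psi+\kappa'\psi$ is nonincreasing on $J$ by \eqref{intertwine}. At a free end, $|\psi\circ q|$ and $\psi'\circ q$ have the exact order $d^{-1/2}$, and $\psi''\circ q=O(d^{-1/2})$. Beyond a pushed end we extend $\psi$ as a $C^2$ function whose derivative is positive and eventually constant. Then $\psi$ has the stated growth, $\psi'\ge c$, and $\psi'+|\psi''|\le C(1+|\psi|)$.

\textbf{Step 4: Proof of \eqref{super}.} Write $\cA\psi+\kappa'\psi=H+E_0+E_1$ with $H$ nonincreasing on $\rr$. Here $E_0$ and $E_1$ are continuous, grow at most linearly, and vanish except to the left and to the right of $J$, respectively. They are zero at a free end. Now use \eqref{drifts}, \eqref{absorb} and $\ip{v,H(z)}\le0$:
\[
\ip{v,\cG\psi(z)}\le-(\kappa'-o(1))\ip{v,\psi(z)}-cn\big(a(0)|v_1|+a(1)v_n\big)+\ip{v,E_0(z)+E_1(z)} .
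\]
Wasserstein convergence gives $\sum_k|E_0(z_k)|=o(n)$, and only ranks $k\le n/2$ contribute to this sum. For these ranks $|v_k|\le|v_1|$, since $v\in\cC$. So $|\ip{v,E_0(z)}|\le o(n)|v_1|$, which is absorbed by the term containing $a(0)$. The same applies to $E_1$. This proves (i).

\textbf{Step 5: Proof of (ii).} Fix $\kappa'\in(\lambda,\kappa)$. For small $u_0<1/5$, the first Dirichlet eigenvalue $\kappa_1$ of $-\varphi''=\kappa_1w\varphi$ on $[u_0,1-u_0]$ is below $\kappa'$. Its positive eigenfunction, extended by zero, satisfies $\varphi''+\kappa_1w\varphi\ge0$ in distributions. As $w$ is continuous, a fine mollification $\hat\varphi\in C_c^\infty(0,1)$ satisfies $\hat\varphi''+\kappa'w\hat\varphi\ge0$.

Let $\hat\psi'=(\hat\varphi/a)\circ F$ and $\hat\psi(-\infty)=0$. By \eqref{intertwine}, $\cA\hat\psi+\kappa'\hat\psi$ is nondecreasing on $\rr$. For small $\eta$ and large $n$, we have $\hat\psi'(z_k)=0$ unless $cn\le k\le(1-c)n$. So the drifts of order $n$ play no role, and
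\[
\ip{v,\cG\hat\psi(z)}\ge-\kappa'Q-o(1)|v|_1 .
\]
The first two claims now follow from \eqref{absorb}. The third holds because $|v_k|\le C|v|_1/n$ in the above range of $k$.
\end{proof}

\subsection{The extreme ranks}

To pass from $\Psi$ to the Euclidean norm, we need to know that the tails of the configuration are fully developed.

\begin{lemma}\label{tails}
Let $\psi$ be as in Proposition \ref{test}(i), let $\zeta>0$, and suppose that $\rho(Z(0))\to0$. The events
\[
H_t=\big\{\Psi(v,Z(t))\ge n^{1/2-\zeta}|v|_2\ \text{ for all }v\in\cC\big\}
\]
satisfy $\pr(H_t)\to1$, uniformly in $t\in[t_n,2t_n]$.
\end{lemma}

\begin{proof}
The function $\Psi(\cdot,z)$ is linear on $\cC$. So it suffices to treat $v=e^k$, and by symmetry $k\ge n/2$. Put $j=n-k$, so that $|e^k|_2\le\sqrt j$. If the end $1$ is pushed, then $\Psi\ge a(1)k\ge c\sqrt{nj}$. Suppose that it is free, and let $\epsilon=\zeta/3$. We claim that for fixed $\gamma\in(0,1-\epsilon]$, with high probability,
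\begin{equation}\label{count}
\#\{i:Z_i(t)\ge\gamma\theta_1^{-1}\log n\}\ge n^{1-\gamma-\epsilon}.
\end{equation}

Grant this for all multiples $\gamma$ of $\epsilon$, and write $j=n^{1-\gamma'}$. If $\gamma'\ge2\epsilon$, choose $\gamma\in(\gamma'-2\epsilon,\gamma'-\epsilon]$. Then the top $j$ particles satisfy $1+|\psi(Z_i(t))|\ge n^{-2\epsilon}\sqrt{n/j}$. For $\gamma'<2\epsilon$ this inequality is trivial. Now \eqref{absorb} gives $\Psi(e^k,Z(t))\ge cn^{-2\epsilon}\sqrt{nj}$, which proves the lemma.

To prove \eqref{count}, put $b=|a'(1)|$, $\varsigma=\sigma(1)^2$ and $\tau=\gamma\log n/(b\theta_1)$. By \eqref{edge}, $\tau\le t_n/2$. Fix a small $\beta>0$. By Lemma \ref{lln}(i) there is an $x_0\ge0$ such that the following statements hold with high probability.
\begin{itemize}
\item During $[t-\tau,t]$, each particle with $\tilde X_i\ge x_0$ has drift at least $-b-\beta$ and variance rate within $\beta$ of $\varsigma$.
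\item At time $t-\tau$, at least $cn$ particles satisfy $\tilde X_i\ge x_0+2$.
\item The center of mass, whose variance rate is $O(1/n)$, moves by less than $1/2$ during $[t-\tau,t]$.
\end{itemize}

Condition on the configuration at time $t-\tau$. The martingale parts of the $X_i$ after that time are orthogonal. By Knight's theorem \cite[Theorem 3.4.13]{KS}, they are time changes of independent standard Brownian motions $\hat W_i$. Let $\vartheta=(2b+\beta)/(\varsigma-\beta)$, and consider the independent events
\[
\{\hat W_i(r)\ge\vartheta r-1\ \text{ for all }r\le(\varsigma+\beta)\tau\}.
\]
Take a particle which starts above $x_0+2$ and for which this event occurs. As long as it stays above $x_0$, it gains at least $bs-1$ in time $s$. Hence it does stay above $x_0$, and it ends above $b\tau=\gamma\theta_1^{-1}\log n$.

By the Cameron--Martin formula each event has probability at least
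\[
\exp\big(-\vartheta^2(\varsigma+\beta)\tau/2-o(\tau)\big).
\]
For $\beta=0$ the main term of the exponent is $-\gamma\log n$. So for small $\beta$ the probability is at least $n^{-\gamma-\epsilon/2}$. Chebyshev's inequality for the binomial law gives \eqref{count}.
\end{proof}

\subsection{The contraction estimate}\label{fix}

Fix $\varepsilon\in(0,1)$ and put $T=(1+\varepsilon/2)t_n$. Choose $\kappa<\lambda$ and $\zeta>0$ such that
\[
e^{-\kappa T}=n^{-1/2-3\zeta},
\]
and take $\psi$ and $\eta$ from Proposition \ref{test}(i). Call a deterministic sequence $z^n\in\cC$ \emph{prepared} if $\rho(z^n)\to0$ and $|\psi(z^n)|_2\le n^{1/2+o(1)}$.

Let $G_t$ be the event that $\rho(Z)<\eta$ throughout $[0,t]$. For a prepared start, Lemmas \ref{lln} and \ref{tails} show that $\pr(G_t\cap H_t)\to1$, uniformly in $t\in[T,T+3]$.

\begin{prop}\label{contract}
Let $Z$ start from a prepared sequence. Let $v$ be an adapted $\cC$-valued process, with $v(0)$ deterministic, such that $\ip{v,\psi(Z)}$ is continuous and $d\ip{v,\psi(Z)}\le d\cI(v,\psi,Z)$. Then for large $n$,
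\begin{align}
\ev\big[\ip{v(T),\psi(Z(T))};G_T\big]&\le n^{-\zeta}|v(0)|_2,\label{c1}\\
\int_T^{T+3}\ev\big[|v(t)|_2;G_t\cap H_t\big]\,dt&\le n^{-1/2-\zeta}|v(0)|_2.\label{c2}
\end{align}
\end{prop}

\begin{proof}
Consider the process
\[
e^{\kappa t}\ip{v(t),\psi(Z(t))}+c\int_0^te^{\kappa s}\Psi(v(s),Z(s))\,ds ,
\]
stopped when $\rho(Z)$ reaches $\eta$. By \eqref{super} it is a nonnegative local supermartingale. Its initial value is at most $n^{1/2+o(1)}|v(0)|_2$. Take expectations at time $T$ to obtain \eqref{c1}. Take expectations at time $T+3$ and use the definition of $H_t$ to obtain \eqref{c2}.
\end{proof}

\section{Monotone random permutations}\label{permsec}

\subsection{Two elementary inequalities}

Let $N$ be a bounded integer-valued random variable and let $g$ be nondecreasing. Then
\begin{equation}\label{onedim}
\max\big(1,\ev|N-\ev N|\big)\;\ev|g(N)-\ev g(N)|\le4\,\mathrm{Cov}(g(N),N).
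\end{equation}
By the triangle inequality it suffices to check this for $g=1_{[y,\infty)}$. In that case the covariance is $\frac12\ev|g(N)-\ev g(N)|$ times $\ev[N\,|\,N\ge y]-\ev[N\,|\,N<y]$. This difference is at least $1$. It is also at least $\ev(N-\ev N)^+=\ev(N-\ev N)^-$, as one sees by separating the cases $y>\ev N$ and $y\le\ev N$.

Next, split an interval $I$ of at least two integers into a lower half $I^-$ and an upper half $I^+$, whose sizes differ by at most one. Put
\[
h_I=1_{I^+}-\frac{|I^+|}{|I|}1_I .
\]
Let $\mathcal T_m$ be the tree of intervals of size at least two obtained by repeatedly splitting $\{1,\dots,m\}$. In dimension $m$, the number $\ip{h_I,e^j}$ vanishes unless $I$ contains $j$ and $j+1$. It always lies between $0$ and $\min(|I|,j,m-j)$. The sizes of the intervals containing $j$ decrease geometrically along the tree, so
\begin{equation}\label{haar}
\sum_{I\in\mathcal T_m}|I|^{-1/2}\ip{h_I,e^j}\le C\sqrt{\min(j,m-j)} .
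\end{equation}

\subsection{Proof of Theorem \ref{perm}}

We may assume that $n$ is large. Let $\ell=\lceil(\log n)^2\rceil$. In this proof all constants are absolute, and $\ev$ refers to the uniform law.

\medskip
\noindent\textbf{Step 1: A filtration.} We go through the sets of names $A\in\mathcal T_n$ with $|A|\ge\ell$, parents before children. When we reach $A$, the set $\{k_1<\dots<k_m\}$ of ranks that it occupies is already known, where $m=|A|$. Put $\omega_j=1_{\{\pi(k_j)\in A^+\}}$.

We reveal $\omega$ by going through $I\in\mathcal T_m$, again parents before children. At the step $s=(A,I)$ the sum $\sum_{j\in I}\omega_j$ is known, and we reveal $N_s=\sum_{j\in I^+}\omega_j$. Let $\cF_s$ be the resulting filtration, and let $f_s$ be the density of $p$ with respect to $U$ on $\cF_s$. Under $U$ the variable $N_s$ is conditionally hypergeometric, and
\[
N_s-\ev[N_s\,|\,\cF_{s-1}]=\ip{h_I,\omega}.
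\]

On each atom of $\cF_{s-1}$, the density $f_s$ is a nondecreasing function of $N_s$. To see this, exchange a name of $A^+$ located in $I^-$ with a name of $A^-$ located in $I^+$. This preserves the atom, raises $N_s$ by one, and does not decrease $p$. These exchanges form a biregular bipartite graph between two consecutive level sets of $N_s$, and averaging over its edges gives the claim.

The final density $f_{\rm end}$ is that of the symmetrization of $p$ over intervals of names of size less than $\ell$. A permutation of such an interval is a product of adjacent transpositions in which each is used at most $\ell$ times. Therefore
\begin{equation}\label{leaves}
\tv{p-U}\le\ell D(p)+\ev(1-f_{\rm end})^+ .
\end{equation}

\medskip
\noindent\textbf{Step 2: Typical steps.} Let $\xi^A=(\xi_{k_1},\dots,\xi_{k_m})$. Say that $A$ is \emph{spread} if
\begin{equation}\label{spread}
\ip{e^j,\xi^A}\ge c_0\sqrt{\frac m{\ell n}}\,\sqrt{\min(j,m-j)}\qquad\text{for }1\le j<m .
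\end{equation}
For small $c_0$ this fails with $U$-probability at most $Cne^{-c\ell}$. Indeed, by Chernoff's bound for sampling without replacement, outside an event of that probability we have
\[
k_{\lceil m/4\rceil}\le0.3n,\qquad k_{\lceil m/2\rceil}\ge0.4n,\qquad n+1-k_{m+1-i}\le3\max(i,\ell)\,n/m\quad\text{for all }i .
\]
Let $j\ge m/2$ and $i=m-j$. For $j'\le\lceil m/4\rceil$ and $j''>j$ we then have
\[
\xi_{k_{j''}}-\xi_{k_{j'}}\ge c\,(n+1-k_{j''})^{-1/2}\ge c\sqrt{m/(i\ell n)} .
\]
Summing as in \eqref{rays} gives \eqref{spread}. The case $j<m/2$ is symmetric. The same summation over all ranks shows that
\begin{equation}\label{xi}
\ip{e^k,\xi}\ge c\sqrt{\min(k,n-k)},\qquad1\le k<n .
\end{equation}

Call the step $s=(A,I)$ \emph{typical} if $A$ is spread and, in case $|I|\ge\ell$, also $|I|/4\le\sum_{j\in I}\omega_j\le3|I|/4$. This event belongs to $\cF_{s-1}$. There are at most $n^2$ steps, so with $U$-probability at least $1-C/n$ all of them are typical. Consequently,
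\begin{equation}\label{stop}
\ev(1-f_{\rm end})^+\le C/n+\sum_s\ev\big[|f_s-f_{s-1}|;\ s\text{ typical}\big].
\end{equation}

At a typical step with $|I|\ge\ell$, the conditional mean absolute deviation of $N_s$ is at least $c\sqrt{|I|}$, by the central limit theorem for the hypergeometric law. Apply \eqref{onedim} given $\cF_{s-1}$. Since the conditional covariance is always nonnegative, we obtain for every step
\begin{equation}\label{step}
\ev\big[|f_s-f_{s-1}|;\ s\text{ typical}\big]\le C\sqrt{\ell/|I|}\;\ev_p\big[\ip{h_I,\omega};\ A\text{ spread}\big].
\end{equation}

\medskip
\noindent\textbf{Step 3: Summation over the two trees.} Let $y^A_j=\ev_p[\omega_j\,|\,k_1,\dots,k_m]-|A^+|/m$. Exchanging the names at the ranks $k_j$ and $k_{j+1}$ shows that $y^A$ is nondecreasing, by the monotonicity of $p$. Its sum is zero, so it is a nonnegative combination of the $e^j$. If $A$ is spread, then \eqref{haar} and \eqref{spread} give
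\[
\sum_{I\in\mathcal T_m}|I|^{-1/2}\ip{h_I,y^A}\le C\sqrt{\ell n/m}\;\ip{y^A,\xi^A}.
\]
The right-hand side is nonnegative whether or not $A$ is spread.

Put $g_i=\ev_p\,\xi_{\pi^{-1}(i)}$. Then $\ev_p\ip{y^A,\xi^A}=\ip{h_A,g}$. Exchanging the names $i$ and $i+1$ shows that $g\in\cC$. We sum \eqref{step} and use \eqref{haar} once more, now with \eqref{xi}:
\[
\sum_s\ev\big[|f_s-f_{s-1}|;\ s\text{ typical}\big]\le C\ell\sqrt n\sum_{A\in\mathcal T_n}|A|^{-1/2}\ip{h_A,g}\le C\ell\sqrt n\,\ip{\xi,g}.
\]
Since $\ip{\xi,g}=R(p)$, the theorem follows from \eqref{leaves} and \eqref{stop}. \qed

\section{Convergence to equilibrium}\label{proofsec}

\subsection{The names given the ranked path}

Start from a deterministic configuration, and number the particles so that $x_1\le\dots\le x_n$. Let $\pi_t(k)$ be the name at rank $k$ at time $t$. Let $(\cZ_t)$ be the filtration of the ranked, uncentered process, which is also the filtration of $B$. Let $p_t$ be the conditional law of $\pi_t$ given $\cZ_t$. For $v\in\cC$ put
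\[
v_k(t)=\ev[v_{\pi_t(k)}\,|\,\cZ_t].
\]
Finally, let $\tau_i$ be the first meeting time of the particles $i$ and $i+1$.

\begin{lemma}\label{names}
Let $t>0$. The following statements hold almost surely.
\begin{enumerate}
\item[(i)] The law $p_t$ is monotone, $v(t)\in\cC$, and $D(p_t)\le\sum_i\pr(\tau_i>t\,|\,\cZ_t)$.
\item[(ii)] For $f=\psi$ and for $f=\hat\psi$, the process $\ip{v(\cdot),f(Z)}$ has a continuous version, with differential $d\cI(v(\cdot),f,Z)$.
\item[(iii)] If $x$ has no ties, then the variables $v_{\pi_t(k)}$, $1\le k\le n$, have pairwise nonpositive covariances given $\cZ_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the exchange of paths familiar from Karlin and McGregor \cite{KM}. At a stopping time, rename the particles by a permutation which is determined by the past and which fixes the current configuration. This leaves the ranked path unchanged. By the strong Markov property, symmetry and uniqueness in law, it also preserves the law of the process.

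(i) Let $i<j$. If particle $j$ is below particle $i$ at time $t$, then the two have met. Exchanging them at their first meeting shows that $p_t$ is monotone. This implies $v(t)\in\cC$, by exchanging the names at two adjacent ranks. On $\{\tau_i\le t\}$ the conditional law of $\pi_t$ is invariant under the exchange of $i$ and $i+1$, which gives the bound on $D(p_t)$.

(ii) By It\^o's formula, $\sum_iv_if(\tilde X_i)$ has the differential $d\cI\big((v_{\pi_t(k)})_k,f,Z\big)$. All integrands are square integrable, as $f,f',f''$ grow at most exponentially. The process $B$ is a Brownian motion in the full filtration and generates $(\cZ_t)$. So conditioning on $\cZ_t$ replaces $v_{\pi_s(k)}$ by $v_k(s)$ in both integrals.

(iii) Each time $r$ has a neighborhood in which the only spacings that vanish are those vanishing at $r$. By compactness there are almost surely times $0=r_0<\dots<r_m=t$, rational except possibly the last, and sets $S_1,\dots,S_m\subset\{1,\dots,n-1\}$ with two properties. First, there are no ties at the times $r_j$. Second, during $[r_{j-1},r_j]$ only spacings in $S_j$ vanish, and at some instant all of them do. There are countably many such data, so we may fix one and work on the event in $\cZ_t$ where it has these properties.

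On this event $g_j=\pi_{r_{j-1}}^{-1}\pi_{r_j}$ lies in the group $\Gamma_j$ generated by the transpositions $(k\;\,k+1)$, $k\in S_j$. Fix $j$ and $\gamma\in\Gamma_j$. Consider the first time in $[r_{j-1},r_j]$ at which all spacings in $S_j$ vanish. If there is one, and no other spacing has vanished since $r_{j-1}$, rename the particles at that time by $\pi_{r_{j-1}}\gamma\pi_{r_{j-1}}^{-1}$. This replaces $g_j$ by $\gamma g_j$ and leaves the other $g_i$ unchanged. Hence, given $\cZ_t$, the $g_j$ are independent and uniform on the groups $\Gamma_j$.

Thus $(v_{\pi_t(k)})_k$ arises from $v$ by finitely many independent uniform shuffles of blocks of coordinates. Each such shuffle preserves nonpositive covariances. This is clear for a pair with at most one index in the block. Suppose that both indices are in the block, and let $y_k$ be the means before the shuffle. The expected product is then at most the average of $y_ky_l$ over $k\ne l$ in the block. This is at most the square of the average of the $y_k$.
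\end{proof}

\subsection{Proof of Theorem \ref{main}: the upper bounds}

We use the notation of Section \ref{fix}.

\medskip
\noindent\textbf{Step 1: Reduction to prepared sequences.} The growth of $\psi$ gives $\psi^2\le C_sV_s^{1/s^2}$ for every $s\in(0,1)$, and hence
\[
|\psi(z)|_2^2\le C_s\Big(\sum_kV_s(z_k)\Big)^{1/s^2}.
\]
Let the start be regular or stationary. By Lemma \ref{lln}(ii) there is a sequence $\epsilon_n\to0$ such that, with high probability, $Z(\sqrt{\log n})$ lies in the set
\[
\{z:\ \rho(z)\le\epsilon_n,\ |\psi(z)|_2\le n^{1/2+\epsilon_n}\}.
\]
Any choice of points from these sets is a prepared sequence. So a limit which holds for all prepared sequences is uniform over these sets.

The distance $d_n$ is nonincreasing in time, and $\sqrt{\log n}+T+3\le(1+\varepsilon)t_n$ for large $n$. By the Markov property, part (i) and the second limit in part (iii) will follow once we show that $d_n(z^n,T+3)\to0$ for every prepared sequence.

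\medskip
\noindent\textbf{Step 2: The spacings.} By Lemma \ref{coupling}(ii), Proposition \ref{contract} applies to $\Delta=Z-Z^0$. As $\psi'\ge c$, we have $|\Delta(0)|_2=|z^n|_2\le n^{1/2+o(1)}$. Thus \eqref{c2} and Lemma \ref{coupling}(i) show that $|\Delta(T+1)|_2\to0$ in probability. By Lemma \ref{coupling}(iii), the laws of $Z(T+2)$ and $Z^0(T+2)$ are at distance $o(1)$. By Step 1 the same is true with $Z^*$ in place of $Z$. Therefore
\begin{equation}\label{rankedmix}
\sup_{t\ge T+2}\Big(\tv{\mathrm{Law}(Z(t))-\nu}+\tv{\mathrm{Law}(Z^0(t))-\nu}\Big)\to0 .
\end{equation}

\medskip
\noindent\textbf{Step 3: Neighbors meet.} Before $\tau_i$, particle $i+1$ is not the lowest and particle $i$ is not the highest. By \eqref{drifts}, the difference $X_{i+1}-X_i$ then has drift at most $C$, and its variance rate lies in $[c,C]$. After a time change it is dominated by a Brownian motion with constant drift. Hence, on $\{\tau_i>T\}$, the conditional probability of $\{\tau_i>T+1\}$ given the past up to $T$ is at most
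\[
C\big(X_{i+1}(T)-X_i(T)\big)\le C\big(\psi(\tilde X_{i+1}(T))-\psi(\tilde X_i(T))\big).
\]
By the exchange of paths, the last difference has mean zero on $\{\tau_i\le T\}\cap G_T$. So the sum over $i$ telescopes:
\begin{equation}\label{meet}
\sum_i\pr(\tau_i>T+1,\,G_T)\le C\,\ev\big[\psi(\tilde X_n(T))-\psi(\tilde X_1(T));G_T\big]\le Cn^{-\zeta}.
\end{equation}
The last inequality is \eqref{c1} for $v(0)=(-1,0,\dots,0,1)$, which applies by Lemma \ref{names}.

\medskip
\noindent\textbf{Step 4: The names.} The vector $\xi$ belongs to $\cC$ and $|\xi|_2^2\le C\log n$. Also $R(p_t)=\ip{\xi,\xi(t)}\le|\xi|_2|\xi(t)|_2$. We apply Theorem \ref{perm} to $p_t$, and then use \eqref{c2} with $v(0)=\xi$, together with \eqref{meet}:
\[
\int_{T+2}^{T+3}\ev\big[\tv{p_t-U};G_t\cap H_t\big]\,dt\le C(\log n)^3n^{-\zeta}+C/n .
\]
The vector $\tilde X(t)$ is a function of $(Z(t),\pi_t)$, and $\tilde\nu$ is the image of $\nu\otimes U$ under that function. Thus
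\[
d_n(z^n,t)\le\tv{\mathrm{Law}(Z(t))-\nu}+\ev\tv{p_t-U}.
\]
Integrating over $[T+2,T+3]$ and using \eqref{rankedmix}, we get $d_n(z^n,T+3)\to0$. \qed

\subsection{Proof of Theorem \ref{main}: the lower bounds}

Now let $t=(1-\varepsilon)t_n$. Choose $\kappa>\lambda$ and $\zeta>0$ with $e^{-\kappa t}=n^{-1/2+\zeta}$, and take $\hat\psi$ and $\eta$ from Proposition \ref{test}(ii).

\medskip
\noindent\textbf{Step 1: Perturbations persist.} Let $v$ be a $\cC$-valued process such that $Q=\ip{v,\hat\psi(Z)}$ is continuous and $dQ\ge d\cI(v,\hat\psi,Z)$. Suppose that, with high probability, $|v(0)|_1\ge cn$ and $\rho(Z)<\eta$ on $[0,t]$.

By \eqref{sub} and It\^o's formula, as long as $\rho(Z)<\eta$ the process $\log Q$ has drift at least $-\kappa-C/n$ and variance rate at most $C/n$. In particular $Q$ does not reach zero during that time. Hence, with high probability,
\begin{equation}\label{persist}
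Q(t)\ge cne^{-\kappa t}=cn^{1/2+\zeta}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Proof of part (ii).} Let $Z'$ start from $(1-\beta)Z^*(0)$, with a small fixed $\beta>0$. By Lemmas \ref{coupling}(i) and \ref{lln}(i), with high probability $\rho(Z')<\eta$ on $[0,t]$ and $|Z^*(0)|_1\ge cn$. By Lemma \ref{coupling}(ii), Step 1 applies to $Z'$ and $v=Z^*-Z'$. As $\hat\psi$ is bounded, we get $|Z^*(t)-Z'(t)|_1\ge cn^{1/2+\zeta}$ with high probability.

The linear function $\Lambda(z)=n^{-1/2}\ip{e^{\lceil n/2\rceil},z}$ is $1$-Lipschitz. It satisfies $\Lambda(v)\ge c|v|_1/\sqrt n$ on $\cC$, as one checks on the vectors $e^k$. Since $Z'-Z^0\in\cC$, we obtain with high probability
\[
\Lambda(Z^*(t))-\Lambda(Z^0(t))\ge cn^\zeta .
\]
By Lemma \ref{coupling}(iv), $\Lambda(Z^0(t))$ is within $\log n$ of a constant with high probability. The same is true of $\Lambda(Z^0(2t_n))$, and hence of $\Lambda(Z^*(t))$ by \eqref{rankedmix}. The two constants differ by at least $cn^\zeta-2\log n$. So the distance between the law of $Z^0(t)$ and $\nu$ tends to one, which proves (ii).

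\medskip
\noindent\textbf{Step 3: The first limit in part (iii).} Draw $x$ from $\tilde\nu$, number the particles in their initial order, and let $v=e^{\lceil n/2\rceil}$. Consider the statistic $\Phi(y)=\sum_iv_i\hat\psi(y_i)$. By Lemma \ref{names} and \eqref{persist},
\[
\ev\big[\Phi(\tilde X(t))\,\big|\,x,\cZ_t\big]\ge cn^{1/2+\zeta}
\]
with high probability. By Lemma \ref{names}(iii), and since $\hat\psi$ is nonnegative and bounded, the conditional variance is at most $Cn$. Hence $\Phi(\tilde X(t))\ge n^{1/2+\zeta/2}$ with high probability.

On the other hand, fix $x$, and with it the numbering. Under the exchangeable law $\tilde\nu$ the statistic $\Phi$ has mean zero and variance at most $Cn$. Thus $\tilde\nu(\Phi\ge n^{1/2+\zeta/2})\le Cn^{-\zeta}$. This completes the proof of Theorem \ref{main}. \qed

\section{Applications}\label{appl}

\subsection{Explicit mixing times}

By Sturm's theory, $\kappa\le\lambda$ if and only if $\varphi''+\kappa w\varphi=0$ has a positive solution on $(0,1)$. This makes $\lambda$ computable for the usual models.

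\begin{exm}
Let the drift be linear in the rank, $a(u)=gu(1-u)$, and let $\sigma$ be constant. The function $\sqrt{u(1-u)}$ solves the equation with $\kappa=g^2/(2\sigma^2)$. By \eqref{edge} this value is $\lambda$, and the cutoff is at time $\sigma^2g^{-2}\log n$.
\end{exm}

\begin{exm}
Consider the Atlas model with linearly decreasing variances from \cite{BFK}:
\[
a(u)=g(1-u),\qquad\sigma(u)^2=s^2\big(1+r(1-u)\big),\qquad r\ge0 .
\]
Write $\kappa=\gamma g^2/(2s^2)$ with $0<\gamma\le1$, and let $\alpha=\sqrt{1-\gamma}$. For $r>0$ the principal solution at $u=1$ is
\[
\sqrt{1-u}\;J_\alpha\big(\sqrt{\gamma r(1-u)}\big),
\]
where $J_\alpha$ is the Bessel function. It is positive on $(0,1)$ exactly when $\gamma r\le j_\alpha^2$, where $j_\alpha$ is the first positive zero of $J_\alpha$. The cutoff is therefore at time
\[
t_n=\frac{s^2\log n}{\gamma\,g^2},
\]
where $\gamma=1$ if $r\le j_0^2$, and otherwise $\gamma\in(0,1)$ is the solution of $\gamma r=j^2_{\sqrt{1-\gamma}}$.

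So there is a phase transition. Suppose that the variance of the smallest company is at most $1+j_0^2\approx6.78$ times that of the largest. Then, to leading order, only the volatility at the top of the market enters the mixing time. Beyond this ratio the rest of the market slows the convergence down.
\end{exm}

\subsection{Portfolio performance}

Let a market satisfying Assumption \ref{asmp} start from a regular sequence, and let $t\ge(1+\varepsilon)t_n$. By Theorem \ref{main}(i) and the Markov property, the law of the whole path $(\mu(t+h))_{h\ge0}$ is within $o(1)$ of its stationary law in total variation.

Consider a portfolio whose weights are a function of the current market weights. Its return relative to the market after time $t$ is a functional of this path. Hence the probability that it beats the market over $[t,t+h]$ is within $o(1)$ of its equilibrium value. This holds uniformly over $h$ and over all such portfolios, symmetric or not. The same conclusion applies to the joint law of the times that the companies spend in the various ranks after $t$.

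The time $t_n$ cannot be lowered in the statement about the path. At time $(1-\varepsilon)t_n$, one observation of the capital distribution curve distinguishes a market started from equal capitalizations from a market in equilibrium. Moreover, in a market in equilibrium, the companies that began in the upper half can at that time still be told apart, as a group, from a random half.

\end{document}
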